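# A short proof of the $p$-adic Gross–Zagier formula at nonsplit primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $p$-adic Gross–Zagier formula on Shimura curves for modular abelian varieties with potentially good ordinary reduction, with no condition at $p$ on the CM field or on the character. This contains Disegni's theorem for nonsplit primes, both as first stated and as restricted in its corrigendum. The local heights at $p$ are treated by a Hecke operator, the Schwarz lemma, and Tate's estimate for traces.

## 1. Introduction and statement of the main result

Perrin-Riou [PR] expressed the $p$-adic height of a Heegner point on an ordinary elliptic curve as the derivative of a $p$-adic $L$-function, for $p$ split in the CM field $E$. Disegni [I] extended her formula to the setting of Yuan–Zhang–Zhang [YZZ]. In [II] he took up nonsplit primes, for characters $\chi$ sufficiently ramified at $p$. After W. Zhang found a mistake, a corrigendum changed this hypothesis: each nonsplit place above $p$ must be inert, and $\chi$ must be unramified there. The results of [D2] were restricted accordingly. The recent proof of Büyükboduk and Neamti [BN], by another method, is over $\mathbf Q$ and assumes that $p$ splits.

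Here we prove the formula with no condition at $p$ on $E$ or $\chi$, and so obtain both versions of the main theorem of [II]. Like [I] and [II], we start from the archimedean results of [YZZ]. We do not assume the split case, nor any lemma of [II].

### 1.1. The main ideas over $\mathbf Q$

**Perrin-Riou's method.** One compares two $q$-expansions, one encoding the derivative and the other the height. They agree place by place away from $p$, up to harmless terms, and the first has no term at $p$. It remains to show that a local height $\langle Z_n,D\rangle_p$ tends to $0$. Here $D$ is a fixed CM divisor, and $Z_n$ is supported on CM points of conductor about $p^n$.

The divisor $Z_n$ is a trace from a high layer $K_m$ of the local anticyclotomic tower. So the height is essentially $\log \mathrm N h$ for some $h\in K_m^\times$. When $p$ splits, $h$ is a unit, and the logarithms of norms of units tend to $0$.

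**The nonsplit case.** Now $h$ need not be a unit. Moreover, the norms of units contain a fixed open subgroup of $\mathbf Z_p^\times$, so that controlling the valuation of $h$ is not enough. (For this reason the description of those norms in the proof of [II, Lemma 4.4.3] appears to be incorrect.) We prove a congruence for $h$ instead.

1. By Jacquet–Langlands, our abelian variety does not occur, at any level, on the definite quaternion algebra ramified at $p$. Hence a Hecke operator which is invertible on it turns $D$ into a sum of differences $z-x$ of $p$-adically close points.
2. By a theorem of Gross, $Z_n$ avoids a fixed disc around $x$. The Schwarz lemma then gives $h\equiv1 \pmod{p^2}$. Ordinarity is used here.
3. So $\log\mathrm Nh=\operatorname{Tr}\log h$ is the trace of an integer of $K_m$. It tends to $0$ by Tate's estimate.

**Relation to earlier work.** These steps replace the intersection theory at nonsplit places in [II] and its corrigendum: the ultrametric inequality on arithmetic surfaces, the approximation by vertical components, and the identification of those components through [D1]. A short argument with formal tori, following Mazur–Tate [MT], replaces the Galois-cohomological bounds on denominators. We also compute only one local integral and no constants, because the constant can be read off from the archimedean formula.

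The overall strategy is Perrin-Riou's, with Hida's $p$-adic Rankin method [Hi]. The norm argument at split places is hers as well; see also [Sh] and [I]. Our Schwartz function at $p$ is a variant of the one in [II], where Gross's theorem is also used. Killing unwanted local terms by Hecke operators is a familiar device, as in [LL]. Kobayashi [Ko] used the archimedean formula to pass from one CM field to another when $\chi$ is trivial.

### 1.2. Statement

**Heegner points.** Let $F$ be a totally real field with adèles $\mathbf A$ and standard additive character $\psi$. Let $E/F$ be a CM extension, with character $\eta$ and norm $q$. Let $A/F$ be a simple modular abelian variety of $\mathrm{GL}_2$-type, and put $M=\mathrm{End}^0(A)$. Fix an embedding $M\subset\mathbf C_p$, inducing a prime $\mathfrak p$, and identify $\mathbf C_p$ with $\mathbf C$ by a field isomorphism. Let $\sigma$ be the automorphic representation of $\mathrm{GL}_2(\mathbf A)$ attached to $A$, with central character $\omega$.

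Let $\chi$ be a finite-order character of $E^\times\backslash\mathbf A_E^{\infty\times}$ such that
$$\omega\cdot\chi|_{\mathbf A^{\infty\times}}=1,\qquad \varepsilon(A_E\otimes\chi)=-1 .$$
The local root numbers determine an incoherent totally definite quaternion algebra $\mathbf B\supset\mathbf A_E$. It has Shimura curves $X_U$, with Jacobians $J_U$ and Hodge classes $\xi$. Put $\pi=\varinjlim_U\mathrm{Hom}^0(J_U,A)\otimes_M\mathbf C$. By Tunnell and Saito, $\mathrm{Hom}_{\mathbf A_E^\times}(\pi\otimes\chi,\mathbf C)$ is a line. For a point $P$ of the tower fixed by $E^\times$, and the Haar measure of mass one, put
$$P(f,\chi)=\int_{\mathrm{Gal}(E^{\rm ab}/E)}f(P-\xi)^\tau\otimes\chi(\tau)\,d\tau\qquad(f\in\pi).$$
Define $\pi^\vee$ and $P^\vee$ likewise from $A^\vee$, and let $(\ ,\ )_\pi=\prod_v(\ ,\ )_v$ be the duality of [YZZ, §1.2.2].

For a Hecke character $\lambda$ of $F$, put
$$\mathscr L_v(\lambda)=\frac{\zeta_{F,v}(2)\,L(\frac12,\sigma_{E,v}\otimes\chi_v\cdot\lambda_v\circ q)}{L(1,\eta_v)\,L(1,\sigma_v,\mathrm{ad})},$$
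divided by $3.14\ldots$ if $v\mid\infty$. Let $\mathscr L(\lambda)$ be the analytically continued product over all places. With $\prod_v dt_v$ giving $E^\times\backslash\mathbf A_E^\times/\mathbf A^\times$ volume one, put
$$Q\Big(\frac{f_1\otimes f_2}{f_3\otimes f_4};\chi\Big)=\frac1{(f_3,f_4)_\pi}\prod_v\mathscr L_v(\mathbf 1)^{-1}\int_{E_v^\times/F_v^\times}\chi_v(t)\,(\pi_v(t)f_{1,v},f_{2,v})_v\,dt_v .$$

**Ordinarity and heights.** Assume that for each $v\mid p$ the representation $V_{\mathfrak p}A$ of $\mathrm{Gal}(\overline F_v/F_v)$ is potentially crystalline and ordinary. The latter means that it has a stable line $W_v^+$ such that $W_v^+(-1)$ is given by a smooth character $\alpha_v$ of $F_v^\times$. We use the following standard consequences (cf. [I, §§1.2–1.3]).

- $A$ and $A^\vee$ have potentially good reduction at $v$, with ordinary $\mathfrak p$-divisible groups.
- The values of $\alpha_v$ are $p$-adic units, and its complex absolute value is $|\cdot|_v^{-1/2}$.
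- $\sigma_v$ is a principal series whose Kirillov model contains $\alpha_v|\cdot|_v\mathbf 1_{\mathscr O_{F,v}}$. In particular $\mathbf B_v$ is split.

Let $\Gamma_F=\mathbf A^{\infty\times}/\overline{F^\times\widehat{\mathscr O}_F^{p,\times}}$. The lines $W_v^+$ define the canonical $p$-adic height $\langle\ ,\ \rangle$ of [Ne], with values in $\Gamma_F\hat\otimes\mathbf C_p$. We normalise all heights over $E$. Away from $p$, the local terms are those of the Néron–Tate height, with $\log|\cdot|_v$ replaced by $F_v^\times\to\Gamma_F$.

**The $p$-adic $L$-function.** Let $\gamma(\vartheta,\psi)=\varepsilon(0,\vartheta,\psi)L(1,\vartheta^{-1})/L(0,\vartheta)$ be Tate's factor, and put
$$e_p(\lambda)=C_p\prod_{v\mid p}\mathscr L_v(\lambda)^{-1}\prod_{w\mid v}\gamma\big(\chi_w\cdot(\lambda_v\alpha_v|\cdot|_v)\circ q,\ \psi_{E,w}\big)^{-1}.$$
Here $\psi_E=\psi\circ\mathrm{Tr}$, and $C_p\ne0$ is a normalising constant which cancels in the theorem. The number $e_p(\mathbf 1)$ is finite and nonzero.

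The $p$-adic $L$-function ([I, Theorem A], in the normalisation of [II]) is the bounded measure $\mathscr L_p$ on $\Gamma_F$ with $\mathscr L_p(\lambda)=e_p(\lambda)\mathscr L(\lambda)$ for all $\lambda$ of finite order. Its derivative $\mathscr L_p'\in\Gamma_F\hat\otimes\mathbf C_p$ at $\mathbf 1$ is characterised by $\ell(\mathscr L_p')=\int\ell\,d\mathscr L_p$ for all continuous homomorphisms $\ell\colon\Gamma_F\to\mathbf Q_p$.

**Theorem A.** *Suppose that $V_{\mathfrak p}A$ is ordinary and potentially crystalline at all $v\mid p$, and that $\varepsilon(A_E\otimes\chi)=-1$. For all $f_1,f_3\in\pi$ and $f_2,f_4\in\pi^\vee$ with $(f_3,f_4)_\pi\neq0$,*
$$\frac{\langle P(f_1,\chi),P^\vee(f_2,\chi^{-1})\rangle}{(f_3,f_4)_\pi}=e_p(\mathbf 1)^{-1}\cdot\mathscr L_p'\cdot Q\Big(\frac{f_1\otimes f_2}{f_3\otimes f_4};\chi\Big).$$

*Remark 1.2.1.* For the height normalised over $F$, the right-hand side acquires a factor $1/2$, as it does in the archimedean formula. That is the form given in [II, Theorem 2.2.1], whose derivative $\mathrm d_F$ is half of ours. The factor seems to have been dropped in passing to [II, Theorem B], which should be read with the height over $E$.

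### 1.3. Organisation of the paper

Section 2 states what we take from [YZZ]. Section 3 reduces Theorem A to the decay of the local heights at $p$, which is proved in §4. The appendix computes a local integral.

## 2. Results from [YZZ]

### 2.1. The kernels

Write $q$ also for the reduced norm, and $x=x_1+x_2$ for the orthogonal decomposition $\mathbf B=\mathbf A_E\oplus\mathbf V_2$. Put
$$a(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\qquad n(b)=\begin{pmatrix}1&b\\&1\end{pmatrix},\qquad w_0=\begin{pmatrix}&1\\-1&\end{pmatrix}.$$
We use Schwartz functions $\phi=\otimes\phi_v$ on $\mathbf B\times\mathbf A^\times$, always the standard Gaussian at infinity. The Weil representation satisfies
$$r(a(y))\phi(x,u)=|y|\,\phi(yx,y^{-1}u),\qquad r(n(b))\phi(x,u)=\psi(buq(x))\,\phi(x,u).$$
A central element $z$ acts by $\phi(zx,z^{-2}u)$. Up to a Weil index, $w_0$ acts by the Fourier transform for $\psi(u\operatorname{Tr}(x\bar x'))$. For $t\in\mathbf A_E^\times$ put $\phi^t(x,u)=\phi(t^{-1}x,q(t)u)$.

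Let $U$ be a small level which fixes $\phi$ on both sides, with $\chi$ trivial on $U_E=U\cap\mathbf A_E^{\infty\times}$. Write $X=X_U$, $J=J_U$ and $\mu_U=F^\times\cap U$. Let $H/E$ be the class field of $U_E$. Sums over $t$ run through $E^\times\backslash\mathbf A_E^{\infty\times}/U_E$.

A holomorphic cusp form $f$ of weight $2$ and central character $\omega^{-1}$ is determined by its coefficients $c(f,y)$, for $y\in\mathbf A^{\infty\times}$. By definition, its Whittaker function at $a(y)g_\infty$ is $|y|\,c(f,y)$ times the standard one at $g_\infty$. For $\varphi\in\sigma$, we write $(f,\varphi)$ for the bilinear Petersson product.

**Analytic kernel.** If $g=\left(\begin{smallmatrix}a&*\\&d\end{smallmatrix}\right)k$ is an Iwasawa decomposition at $v$, put $\delta_v^\circ(g)=a/d$. This is defined up to elements of absolute value one. For $\delta=\delta^\circ$, or another function with the same transformation law on the left, put
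$$I(g,\lambda,\delta,\phi)=\sum_t\chi(t)\sum_{\gamma\in P(F)\backslash\mathrm{GL}_2(F)}\lambda(\delta(\gamma g))\sum_{u\in\mu_U^2\backslash F^\times}\ \sum_{x_1\in E}r(\gamma g)\phi^t(x_1,u).$$
Here $P$ is the Borel subgroup, and the series is continued analytically in $\lambda|\cdot|^s$. The kernel of [YZZ] is $I^\circ(s)=I(\cdot,|\cdot|^s,\delta^\circ,\phi)$, our $s$ being half of theirs.

For $\phi=\phi_1\otimes\phi_2$ the series is a sum of products of theta series and Eisenstein series. Put $a_1=uq(x_1)$ and $a_2=1-a_1$. The nonconstant Eisenstein terms contribute
$$\sum_t\chi(t)\sum_{u,\,x_1:\ a_2\ne0}r(a(y))\phi_1^t(x_1,u)\prod_v\mathscr W_v\tag{2.1.1}$$
to the Whittaker function at $a(y)$, where
$$\mathscr W_v=\int_{F_v}\lambda_v\big(\delta_v(w_0n(b)a(y))\big)\ r(w_0n(b)a(y))\phi^t_{2,v}(0,u)\ \psi_v(-a_2b)\,db .$$
For finite $v$, take (2.1.1) for $I^\circ(s)$ and differentiate only the factor $\mathscr W_v$ at $s=0$. We write the resulting coefficient, normalised like $c(f,y)$, as $k_v(y)\log|\varpi_v|$.

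**Geometric kernel.** The CM points $[\beta]$ of $X$ are indexed by $\beta\in E^\times\backslash\mathbf B^{\infty\times}/U$, and $\mathrm{Gal}(E^{\rm ab}/E)$ acts by left multiplication. Define a divisor on $X_H$ by
$$D_y=\sum_t\chi(t)\sum_{x\in\mathbf B^{\infty\times}/U}\phi^\infty\big(yx,\,y^{-1}q(x)^{-1}\big)\,[tx].$$
A superscript $0$ denotes the modification to degree zero by Hodge classes. For a height pairing $h$ on $J$, let $Z_h$ be the series with coefficients $h(D_y^0,[1]^0)$.

For disjoint divisors on $X_H$ and a finite place $w$ of $H$, let $m_w$ be the intersection number at $w$ of their admissible extensions [YZZ, §§7.1–7.2]. In degree zero this is Néron's symbol. Put $m_v=[H:E]^{-1}\sum_{w\mid v}f_{w/v}\,m_w$, where $f_{w/v}$ is the residue degree. Then $m_v\log|\varpi_v|$ is the term at $v$ of the Néron–Tate height.

### 2.2. The statements

**(Y1) The archimedean formula** [YZZ, Theorem 1.2]. The identity of Theorem A holds for the Néron–Tate height, with $e_p(\mathbf 1)^{-1}\mathscr L_p'$ replaced by $\mathscr L'=\frac d{ds}\mathscr L(|\cdot|^s)|_{s=0}$. (In [YZZ] the height is over $F$, and the torus has volume $2L(1,\eta)$.) By positivity, $\mathscr L'=0$ implies $P(f,\chi)=0$ for all $f$.

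**(Y2) Modularity and the kernel identity** [YZZ, Theorems 3.17, 3.21, 3.22 and §5.1]. The correspondences defining the $D_y$ are the coefficients of a cusp form with values in $\mathrm{End}^0(J)\otimes\mathbf C$, fixed by the stabiliser of $\phi^\infty$. Its Petersson product with any $\varphi\in\sigma$ is a combination of endomorphisms $f_2^\vee\circ f_1$ with $f_1\in\pi$, $f_2\in\pi^\vee$. Moreover
$$({I^\circ}'(0),\varphi)=2\,(Z_{\rm NT},\varphi).$$

**(Y3) Unfolding** (Waldspurger; see [YZZ, §2.3]). If $\varphi$ has $\psi^{-1}$-Whittaker function $\prod W_v$, then $(I(\cdot,\lambda,\delta,\phi),\varphi)$ is a fixed nonzero multiple of the product of the integrals
$$P_v(\lambda_v)=\int_{E_v^\times/F_v^\times}\chi_v(t)\int_{N(F_v)\backslash\mathrm{GL}_2(F_v)}\lambda_v(\delta_v(g))\,W_v(g)\,r(g)\phi_v(t^{-1},q(t))\,dg\,dt .$$
The unfolding uses only the transformation law of $\delta$. For finite $v$, unramified $\lambda_v$ and $\delta_v=\delta_v^\circ$, the integral is a rational function of $\lambda_v(\varpi_v)$, regular at $1$. For unramified data it equals $L(\frac12,\sigma_{E,v}\otimes\chi_v\cdot\lambda_v\circ q)/L(1,\eta_v\lambda_v^2)$.

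**(Y4) Test data** [YZZ, §§5.2–5.3]. Let $S_1$ be a finite set of at least two nonsplit finite places. Let $S_2$ consist of two split places where $\sigma$ and $\chi$ are unramified. Writing $d_v$ for the different, consider these conditions.

- (a) For $v\in S_1$: $\phi_v(x,u)=0$ if $v(uq(x))\ge-v(d_v)$ or $v(uq(x_2))\ge-v(d_v)$.
- (b) For $v\in S_2$: $U_v$ is maximal, and $r(g)\phi_v(0,u)=0$ for all $g$ and $u$.
- (c) At the other nonsplit finite places all data are unramified, $\phi_v$ is standard and $U_v$ is maximal.
- (d) $U$ is a sufficiently small product of principal congruence subgroups.

At each place there are $\phi_v$, $W_v$ with $P_v(\mathbf 1)\ne0$. They can be chosen to satisfy (a) at $S_1$ and (b) at $S_2$.

**(Y5) Local comparison** [YZZ, §7.4, Theorem 7.8]. Assume (a)–(d), and let $y\in F_+^\times\mathbf A^{S_1\infty\times}$. If $v$ splits in $E$, then $k_v(y)=0$, and $m_w(D_y,[1])=0$ for each $w\mid v$. If $v$ is nonsplit, then
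$$k_v(y)=2\,m_v(D_y,[1])+c(\Theta_v,y).$$
Here $\Theta_v=0$ for $v\notin S_1$. For $v\in S_1$, the form $\Theta_v$ is orthogonal to $\sigma$. It is a $\chi$-average of theta series of the definite quaternion algebra $B(v)/F$ which differs from $\mathbf B$ only at $v$. Its Schwartz function is $\phi_v'\otimes\phi^v$, where $\phi_v'$ depends only on $\phi_v$ and $U$. It is cuspidal by (b).

## 3. Structure of the proof

### 3.1. Choice of the data

Fix a continuous homomorphism $\ell\colon\Gamma_F\to\mathbf Q_p$, with components $\ell_v$. It suffices to prove Theorem A after applying $\ell$. All limits of sequences below are $p$-adic.

**Schwartz functions.** Choose $S_1$ and $S_2$ prime to $p$. By (Y4), choose $\phi_v$, $W_v$ for $v\nmid p$ such that $P_v(\mathbf 1)\ne0$ and (a)–(c) hold away from $p$. Let $S$ be a finite set containing $S_1$, $S_2$ and the places above $p\infty$, outside which everything is unramified.

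For $v\mid p$, as $\mathbf B_v$ is split, there is $\mathrm j\in\mathbf V_{2,v}$ with $q(\mathrm j)=-1$. Take $r\geq1$ such that $\chi_v$ and $\alpha_v$ are trivial on units congruent to $1$ modulo $p^r$. Let $\phi_v$ be the characteristic function of $\Xi_v\times(1+p^r\mathscr O_{F,v})$, where
$$\Xi_v=(1+p^r\mathscr O_{E,v})+\mathrm j\,(1+p^r\mathscr O_{E,v}).$$
Thus $x_1$ and $x_2$ are invertible on $\Xi_v$, while $q$ has zeros there. Take $U$ as in (d), maximal outside $S$ and small at each place of $S_1$.

**Cusp forms.** For $v\mid p$, let $W_{v,n}$ be the Whittaker function with
$$W_{v,n}(a(y)w_0)=\alpha_v(y)\,|y|\,\mathbf 1_{p^{-n}\mathscr O_{F,v}}(y).$$
Since $w_0a(p^{-1})=p^{-1}a(p)w_0$, we have
$$|p|_v^{-1}\sigma_v(a(p^{-1}))W_{v,n}=(\alpha_v/\omega_v)(p)\,W_{v,n+1}.\tag{3.1.1}$$
In particular, any given compact subgroup of $N(F_v)$ fixes $W_{v,n}$ for large $n$. Let $\varphi_n\in\sigma$ correspond to $\prod_{v\nmid p}W_v\prod_{v\mid p}W_{v,n}$.

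**The ordinary projector.** For $n\ge r'$, let $\mathrm K_n\subset\mathrm{GL}_2(\mathscr O_{F,p})$ consist of the matrices which are upper unipotent modulo $p^{r'}$ and upper triangular modulo $p^n$. Fix $r'\ge r$ such that $\mathrm K_{r'}$ fixes $\phi_p$. Let $\mathbf S$ be the finite-dimensional space of cusp forms of weight $2$, character $\omega^{-1}$ and level $\mathrm K^p\mathrm K_{r'}$. Here $\mathrm K^p$ is maximal outside $S$, and fixes $\phi^p$ and the $\phi_v'$.

Let $\mathrm U_p=\sum_{b\in\mathscr O_{F,p}/p}n(b)a(p)$, with $p$ placed at the places above $p$. It maps level $\mathrm K_{n+1}$ to level $\mathrm K_n$. We have $c(\mathrm U_pf,y)=c(f,py)$ if $\psi$ is trivial on $y_p\mathscr O_{F,p}$. We consider only such $y$, since the other coefficients of our forms vanish.

The eigenvalues of $\mathrm U_p$ on $\mathbf S$ are algebraic integers. So $e_{\rm ord}=\lim\mathrm U_p^{n!}$ exists on $\mathbf S$, and is a polynomial in $\mathrm U_p$. Fix a large $k$, and put
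$$\Lambda(f)=(e_{\rm ord}f,\varphi_k)\qquad(f\in\mathbf S).$$
By (3.1.1), $(\mathrm U_p^nf,\varphi_k)=\mathsf a^n(f,\varphi_{k+n})$ for an algebraic $p$-adic unit $\mathsf a$. Hence for $f$ of any level $\mathrm K^p\mathrm K_m$, the limit of $\mathrm U_p^{n!}f$ exists in $e_{\rm ord}\mathbf S$, and
$$\Lambda\big(\lim_n\mathrm U_p^{n!}f\big)=\lim_n\,(f,\varphi_{k+n!}).\tag{3.1.2}$$

### 3.2. Analytic kernel

Let $\lambda$ be a finite-order character of $\Gamma_F$. Put $\phi_\lambda(x,u)=\lambda_p(uq(x_1))\,\phi(x,u)$. Let $\delta_v=\delta_v^\circ$ for $v\nmid p$, and
$$\delta_v\begin{pmatrix}a&b\\c&d\end{pmatrix}=\frac{ad-bc}{c^2}\qquad(v\mid p).$$
The singularity at $c=0$ is harmless. Indeed, $q$ is a submersion on the support of $\phi_{2,v}$, so $r(g)\phi_{2,v}(0,u)$ vanishes unless $c\ne0$ and $d/c$ lies in a fixed compact set. The function $\phi_\lambda$ is still invariant under $U_E$, so we may define
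$$I(\lambda)=\frac{L^S(1,\eta\lambda^2)}{L^S(1,\eta)}\ I(\cdot,\lambda,\delta,\phi_\lambda).$$

**Proposition 3.2.1.** *$I(\lambda)$ is a holomorphic cusp form of weight $2$ and level $\mathrm K^p\mathrm K_m$, for some $m$ depending on $\lambda$. There are measures $\mu_y$ on $\Gamma_F$, bounded uniformly in $y$, such that $\mu_y(\lambda)=c(I(\lambda),y)$ and*
$$\int\ell\,d\mu_y=\sum_{v\nmid p\infty}k_v(y)\,\ell_v(\varpi_v).$$

*Proof.* For $z\in1+p^{r'}\mathscr O_{F,p}$ we have $\delta(ga(z))=z^{-1}\delta(g)$ and $r(a(z))\phi_\lambda=\lambda(z)\phi_\lambda$. So $a(z)$ fixes $I(\lambda)$. So do $N(\mathscr O_{F,p})$ and, by smoothness, small lower unipotent matrices. The centre acts by $\omega^{-1}$. This gives the level.

Suppose that $\lambda_v=\mathbf 1$. By Fourier inversion, $\mathscr W_v$ is then a Weil index times the density at $a_2$ of the image of $r(a(y))\phi^t_{2,v}(x_2,u)\,dx_2$ under $uq$. In particular,
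$$\mathscr W_v=0\ \text{ unless }a_2\in uq(\mathbf V_{2,v}).\tag{3.2.1}$$
For $v\mid p$ we have $\delta_v(w_0n(b)a(y))=y^{-1}$. So the same description holds there for every $\lambda|\cdot|^s$, up to its value at $y_v^{-1}$.

At $p$ the density vanishes at $0$, and so does $\phi_{2,v}$. Hence both parts of the constant term of the Eisenstein series vanish whenever $g_p$ is upper triangular. At infinity, the coefficient of index $a_2$ at $s=0$ is zero for $a_2<0$, and is holomorphic of weight one for $a_2>0$ [YZZ, §2.5]. Also $x_1\neq0$, by the choice of $\phi_p$. Thus the expansion of $I(\lambda)$ at such $g$ is holomorphic and has no constant term. As $\mathrm{GL}_2(F)$ is dense in $\mathrm{GL}_2(F_p)$, the form is holomorphic and cuspidal.

Its coefficients are given by the finitely many terms of (2.1.1) with $a_1$ and $a_2$ totally positive. Up to one overall constant, each term of $c(I(\lambda),y)$ has the shape
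$$\beta\cdot\lambda_p(a_1)\prod_{v\nmid p\infty}F_v(\lambda_v(\varpi_v)).\tag{3.2.2}$$
The numbers $\beta$ are independent of $\lambda$. They are $p$-adically bounded, because the two factors $|y|_p^{1/2}$ cancel against our normalisation of coefficients.

The $F_v$ are Laurent polynomials, almost all equal to $1$: they are $\mathscr W_v$ for $v\in S$, and $L(1,\eta_v\lambda_v^2)\mathscr W_v$ otherwise. Split the integral over $b$ according to $|b|$. This shows that the coefficients of $\mathscr W_v$ are combinations of values of $\phi_{2,v}$ over the ring generated by $|\varpi_v|^{\pm1/2}$ and the roots of unity. That ring is $p$-integral, and multiplying by $L(1,\eta_v\lambda_v^2)$ preserves integrality. So (3.2.2) defines a finitely supported measure, with a uniform bound.

Since $\mathbf B$ is incoherent, $a_2\notin uq(\mathbf V_{2,v})$ for some $v$. For a term which is not identically zero, this $v$ does not divide $p\infty$. By (3.2.1), the product of the $F_v$ then vanishes at $\lambda=\mathbf 1$. So $\lambda_p(a_1)$ does not contribute to the derivative. The contribution of $F_v$ is the one which defines $k_v(y)$, with $\ell_v(\varpi_v)$ in place of $\log|\varpi_v|$. ∎

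The measures $\mu_{p^{n!}y}$ are uniformly bounded, and they converge on every finite-order character. So they converge on every continuous function. The limits are the coefficients of an $\mathbf S$-valued measure $\mathscr I$, because $\mathbf S$ is finite-dimensional and hence closed under coefficientwise limits. We have $\mathscr I(\lambda)=\lim\mathrm U_p^{n!}I(\lambda)$. The form $\mathscr I'=\int\ell\,d\mathscr I\in\mathbf S$ satisfies
$$c(\mathscr I',y)=\lim_n\sum_{v\nmid p\infty}k_v(p^{n!}y)\,\ell_v(\varpi_v).\tag{3.2.3}$$

**Proposition 3.2.2.** *There is a constant $C\neq0$ such that*
$$\Lambda(\mathscr I')=C\,\ell(\mathscr L_p'),\qquad 2\Lambda(Z_{\rm NT})=C\,e_p(\mathbf 1)\,\mathscr L'.$$

*Proof.* By (Y3) and Proposition A.1, for $n$ large in terms of $\lambda$,
$$(I(\lambda),\varphi_n)=C(\lambda)\,e_p(\lambda)\,\mathscr L(\lambda).$$
Here $C(\lambda)$ is a rational function of the $\lambda_v(\varpi_v)$ for $v\in S$, $v\nmid p\infty$. It is independent of $n$, and it is regular and nonzero at $\mathbf 1$. Put $C=C(\mathbf 1)$. By (3.1.2), $\Lambda(\mathscr I(\lambda))=C(\lambda)\mathscr L_p(\lambda)$. After clearing the denominator, this is an identity of measures. Since $\mathscr L_p(\mathbf 1)=0$, differentiating it gives the first formula.

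Now apply (Y3) to $I^\circ(s)$. At $s=0$ its local integrals are those of $I(\mathbf 1)$; at $p$ this uses the absolute convergence in Proposition A.1. The global $L$-value vanishes, so only these values enter the derivative. Hence $({I^\circ}'(0),\varphi_n)=C\,e_p(\mathbf 1)\mathscr L'$ for large $n$. The second formula follows from (Y2) and (3.1.2). ∎

### 3.3. Geometric kernel

We recall the formalism of $p$-adic heights; see [Ne], [MT] and [I, §4]. On each simple factor of $J$, choose splittings of the Hodge filtrations above $p$ which are stable under endomorphisms. On the $\mathfrak p$-part of $A^\vee$, take those given by the ordinary lines. The resulting heights are functorial and Galois-invariant, and they induce the canonical pairing of §1.2.

Let $K/F_v$ be finite, and let $G$ be an extension by $\mathbf G_m$, over $K$, of $J$ or of a product of its factors. The local height is a continuous homomorphism
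$$\mathsf h\colon G(K)\to K^\times\hat\otimes\mathbf Q_p$$
which extends the natural map on $K^\times$. It is compatible with pullbacks.

From now on, "degree zero" means degree zero on every geometric component. A divisor $Z$ of degree zero on $X_K$ defines an extension $G_Z$ of $J$. Its points are the divisors of degree zero prime to $Z$, modulo those $\operatorname{div}f$ with $f(Z)=1$. Write $[D]_Z$ for the class of $D$, and put $\langle Z,D\rangle_K=\mathsf h([D]_Z)$. This symbol is bi-additive, and its valuation is Néron's symbol. For $K'/K$ finite,
$$\langle\operatorname{Tr}_{K'/K}Z',D\rangle_K=\mathrm N_{K'/K}\langle Z',D\rangle_{K'}.\tag{3.3.1}$$
Put $\ell_K=\ell_v\circ\mathrm N_{K/F_v}$. For disjoint divisors of degree zero on $X_H$,
$$\ell\langle Z,D\rangle=\sum_{v\nmid p\infty}m_v(Z,D)\,\ell_v(\varpi_v)+[H:E]^{-1}\sum_{w\mid p}\ell_{H_w}\langle Z,D\rangle_{H_w}.\tag{3.3.2}$$

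Let $Z_\ell\in\mathbf S$ be the kernel for $h=\ell\langle\ ,\ \rangle$. By multiplicity one, $\ell$ of the left-hand side of Theorem A equals $\mathfrak h_\ell\cdot Q$ for a scalar $\mathfrak h_\ell$. The analogous scalar $\mathfrak h_{\rm NT}$ is $\mathscr L'$, by (Y1).

**Lemma 3.3.1.** *There is a single constant $\kappa$ with $\Lambda(Z_\ell)=\kappa\,\mathfrak h_\ell$ and $\Lambda(Z_{\rm NT})=\kappa\,\mathscr L'$.*

*Proof.* As $e_{\rm ord}$ is a polynomial in $\mathrm U_p$, the functional $\Lambda$ is the Petersson product with an element of $\sigma$. By (Y2), $\Lambda(Z_h)$ is then a combination, independent of $h$, of the numbers $\sum_t\chi(t)\,h(f_2^\vee f_1[t]^0,[1]^0)$. By functoriality and Galois invariance, each of these is a fixed multiple of $h(P(f_1,\chi),P^\vee(f_2,\chi^{-1}))$. ∎

### 3.4. Kernel identity

**Theorem 3.4.1.** $\Lambda(\mathscr I')=2\Lambda(Z_\ell)$.

**Lemma 3.4.2.** *Theorem 3.4.1 implies Theorem A.*

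*Proof.* With Proposition 3.2.2 and Lemma 3.3.1, it gives
$$C\,\ell(\mathscr L_p')=2\kappa\,\mathfrak h_\ell,\qquad C\,e_p(\mathbf 1)\,\mathscr L'=2\kappa\,\mathscr L'.$$
If $\mathscr L'\ne0$, then $2\kappa=C\,e_p(\mathbf 1)$, and so $\mathfrak h_\ell=e_p(\mathbf 1)^{-1}\ell(\mathscr L_p')$. If $\mathscr L'=0$, the Heegner points vanish by (Y1). Then $\mathfrak h_\ell=0$, and the first identity gives $\ell(\mathscr L_p')=0$. ∎

### 3.5. Comparison away from $p$

Our $\phi$ does not satisfy (a) or (c) at the nonsplit places above $p$. This does not matter, because (Y5) can be applied one coefficient at a time.

**Lemma 3.5.1.** *The conclusions of (Y5) hold for our $\phi$ and all $y$, at every finite place $v$ other than the nonsplit places above $p$.*

*Proof.* Let $S'$ be the set of excluded places. Choose $b\in F_+^\times$ very close to $y$ at $S_1$, and of very negative valuation at $S'$. By smoothness we may assume that $y=b$ at $S_1$.

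For $v'\in S'$, the coefficients of index $y$ depend only on the values of $\phi_{v'}$ on the locus $uq(x)=y_{v'}$. For $k_v$, this follows from the description of $\mathscr W_{v'}$ as a density. So we may multiply $\phi_{v'}$ by the characteristic function of $|uq(x)|=|y_{v'}|$.

Next apply $r(a(y_{v'}/b))$. Up to a common factor, this moves the index into $b\,\mathbf A^{S_1S'\infty\times}$. On the new support, $|uq(x)|=|b|$ and $|uq(x_2)|=|b/y_{v'}|$, so (a) holds at $v'$. Neither operation changes $U$ or the functions $\phi_v'$ for $v\in S_1$. Now apply (Y5) with $S_1\cup S'$ in place of $S_1$. ∎

Let $\mathscr H$ be the spherical Hecke algebra outside $S$, over $\mathbf Z$. It is generated by the usual operators $T_v$ and $S_v^{\pm1}$. It acts on divisors, and we write $T^{\rm t}$ for the transposed correspondence. It also acts on systems of coefficients, supported on those $y$ which are integral outside $S$. Namely, $S_v$ acts by $\omega^{-1}(\varpi_v)$, and
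$$(T_vc)(y)=c(y\varpi_v)+|\varpi_v|^{-1}\omega^{-1}(\varpi_v)\,c(y\varpi_v^{-1}).$$
Let $\nu\colon\mathscr H\to M$ be the system of eigenvalues of $\sigma^\vee$. Then $\Lambda(Tf)=\nu(T)\Lambda(f)$.

**Lemma 3.5.2.** *Let $T\in\mathscr H$.*

1. *$T$ transforms the system $(D_y)$ into $(T^{\rm t}D_y)$.*
2. *$m_w(T^{\rm t}Z,D)=m_w(Z,TD)$ whenever $Z$ avoids the $\mathscr H$-translates of the points of $D$. This condition holds for $Z=D_y$ and $D=[1]$.*

*Proof.* (1) We have $S_v^{\rm t}=S_v^{-1}$, which acts on $D_y$ by $\chi(\varpi_v)=\omega^{-1}(\varpi_v)$. Also $T_v^{\rm t}=S_v^{-1}T_v$. If $v(y)=n$, the factor at $v$ of $D_y$ is $S_v^{-n}T(\varpi_v^n)$, where $T(\varpi_v^n)$ is the sum over integral matrices whose determinant has valuation $n$. So the claim is the classical relation
$$T_vT(\varpi_v^n)=T(\varpi_v^{n+1})+|\varpi_v|^{-1}S_vT(\varpi_v^{n-1}).$$

(2) This is the projection formula. Outside $S$, the model is smooth, admissible extensions are Zariski closures, and the two maps of a Hecke correspondence are finite flat. Above $S$, the two maps are finite flat, are étale away from the cusps, and preserve the Hodge bundle. So pullback and pushforward preserve admissibility. The last assertion holds because $\phi_v$ vanishes on $E_vU_v\times F_v^\times$ for $v\mid p$. ∎

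Say that $T$ has *degree zero* if it kills $\mathbf Z[\pi_0(X_{\overline F})]$. Then so does $T^{\rm t}$, and both kill the Hodge classes. The next proposition is proved in §4.

**Proposition 3.5.3.** *There is $T\in\mathscr H\otimes\mathbf Z_p$ of degree zero, with $\nu(T)\ne0$ in $M_{\mathfrak p}$, such that for every $y$ and every place $w\mid p$ of $H$,*
$$\lim_{n\to\infty}\ell_{H_w}\big\langle T^{\rm t}D_{p^ny},\,T[1]\big\rangle_{H_w}=0 .$$

*Proof of Theorem 3.4.1.* Put $\Theta=\sum_{v\in S_1}\ell_v(\varpi_v)\Theta_v\in\mathbf S$. By (3.2.3) and Lemmas 3.5.1 and 3.5.2,
$$c(T^2\mathscr I',y)=2\lim_n\sum_{v\nmid p\infty}m_v\big(T^{\rm t}D_{p^{n!}y},T[1]\big)\,\ell_v(\varpi_v)+c(T^2e_{\rm ord}\Theta,y).$$
By (3.3.2) and Proposition 3.5.3, the limit equals
$$\lim_n\ell\big\langle T^{\rm t}D_{p^{n!}y},T[1]\big\rangle=c(T^2e_{\rm ord}Z_\ell,y).$$
So $T^2(\mathscr I'-2e_{\rm ord}Z_\ell-e_{\rm ord}\Theta)=0$. Apply $\Lambda$, using $\nu(T)\ne0$ and $\Lambda(\Theta)=0$. ∎

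## 4. Local heights at $p$

Let $w$ be a place of $H$ above $v\mid p$, and embed $\overline F$ in $\overline{H}_w\subset\mathbf C_p$. Let $K/H_w$ be a finite extension over which $A$ has good reduction and the components of $X$ are defined. Identify $\mathbf B_v$ with $M_2(F_v)$ so that $U_v\subset\mathrm{GL}_2(\mathscr O_{F,v})$.

### 4.1. CM points of large conductor

Let $\mathscr C_n$ be the set of CM points $[\beta]$ such that $\beta_v\in E_v^\times x$ for some $x\in\Xi_v$ with $v(q(x))\ge n$. It is stable under $\mathrm{Gal}(\overline E/E)$ and under Hecke correspondences away from $v$. The divisor $D_y$ is supported on $\mathscr C_{v(y)}$, and its coefficients are bounded independently of $y$.

**Lemma 4.1.1.** *As $n\to\infty$, the image of $E_v^\times\cap\beta_v\mathrm{GL}_2(\mathscr O_{F,v})\beta_v^{-1}$ in $\mathscr O_{E,v}^\times/\mathscr O_{F,v}^\times$ shrinks to $1$, uniformly for $[\beta]\in\mathscr C_n$.*

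*Proof.* Otherwise, compactness gives $t\in\mathscr O_{E,v}^\times-\mathscr O_{F,v}^\times$, $x\in\Xi_v$ and $g\in\mathrm{GL}_2(\mathscr O_{F,v})$ with $q(x)=0$ and $tx=xg$. Then $t$ preserves the image of $x$, which is a line, and acts on it by some $c\in F_v$. So $(t-c)x=0$, and hence $(t-c)x_1=0$. As $x_1$ is invertible, $t=c$, a contradiction. ∎

The subgroup $E^\times/F^\times$ of $\mathbf A_E^{\infty\times}/\mathbf A^{\infty\times}$ is discrete and cocompact. So every continuous homomorphism $\mathscr O_{E,v}^\times/\mathscr O_{F,v}^\times\to\mathbf Q_p$ extends to a homomorphism
$$\rho\colon\mathbf A_E^{\infty\times}/E^\times\mathbf A^{\infty\times}\to\mathbf Q_p$$
unramified outside $v$. Choose a nonzero one, scaled to have image $\mathbf Z_p$. If $v$ splits, then $\mathscr O_{E,v}^\times/\mathscr O_{F,v}^\times\cong\mathscr O_{E,w}^\times$. In that case we choose $\rho$ so that, on $E_w^\times=F_v^\times$,
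$$\ell_v=c'\rho_w+c''\operatorname{val}\qquad\text{for some }c',c''\in\mathbf Q_p.\tag{4.1.1}$$

Let $E_m/E$ be cut out by $\rho$ modulo $p^m$, and put $K_m=KE_m$. The union of the $K_m$ is a ramified $\mathbf Z_p$-extension of $K$. So their residue fields are eventually constant. By Tate [Ta, §3.1] the valuations of their differents tend to infinity, that is,
$$\operatorname{Tr}_{K_m/K}(\mathscr O_{K_m})\to0 .\tag{4.1.2}$$

**Lemma 4.1.2.** *Given $m$, for large $n$ every closed point of $X_K$ in $\mathscr C_n$ is the trace of a closed point of $X_{K_m}$.*

*Proof.* The stabiliser of $[\beta]$ in $\mathbf A_E^{\infty\times}$ is $E^\times(\mathbf A_E^{\infty\times}\cap\beta U\beta^{-1})$. By Lemma 4.1.1, $\rho$ maps it into $p^m\mathbf Z_p$ for large $n$. So the residue field of the point contains $K_m$. ∎

### 4.2. Integrality of the ordinary height

Let $\mathfrak m=\ker\nu$. If $\nu$ does not occur in a finite-dimensional rational representation of $\mathscr H$, then some element of $\mathscr H-\mathfrak m$ kills that representation. So there is $R\in\mathscr H-\mathfrak m$ whose action on $J$ factors as
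$$J\xrightarrow{\ \mathrm p\ }A_0\xrightarrow{\ \mathrm i\ }J,$$
with $A_0$ isogenous to a power of $A^\vee$. Replacing $R$ by a multiple, we may assume that $\mathscr O_M$ acts on $A_0$. We have $\mathrm p\circ T=\nu(T)\,\mathrm p$ for all $T\in\mathscr H$.

The formal group of $A_0$ over $\mathscr O_K$ is a product indexed by the primes of $M$ above $p$. Its factor $\widehat A_{\mathfrak p}$ is of multiplicative type, by ordinarity. Since $M$ is generated by the Hecke eigenvalues, we can fix
$$\epsilon=\sum_ic_iR_i\qquad(c_i\in\mathbf Z_p,\ R_i\in\mathscr H)$$
such that $\nu(\epsilon)\in\mathscr O_M\otimes\mathbf Z_p$ is nonzero at $\mathfrak p$ and zero at the other primes.

Let $K'/K$ be finite, and let $G$ be an extension of $A_0$ by $\mathbf G_m$ over $K'$. It extends uniquely to an extension of the abelian scheme by $\mathbf G_m$ over $\mathscr O_{K'}$. Let $\widehat G$ be its formal group, and $\widehat G_{\mathfrak p}\subset\widehat G$ the preimage of $\widehat A_{\mathfrak p}$.

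**Lemma 4.2.1.** *There are a nonzero $N_1\in\mathbf Z_p$, depending only on the residue field of $K'$, and a homomorphism $\mathsf s\colon\widehat G_{\mathfrak p}\to\widehat{\mathbf G}_m$ over $\mathscr O_{K'}$, such that $N_1\mathsf h=\mathsf s$ on the points of $\widehat G_{\mathfrak p}$.*

*Proof.* The group $\widehat G_{\mathfrak p}$ is an extension of groups of multiplicative type, so it is of multiplicative type. The character lattices form an exact sequence of unramified Galois modules
$$0\to X^*(\widehat A_{\mathfrak p})\to X^*(\widehat G_{\mathfrak p})\to\mathbf Z_p\to0 .$$
Let $f$ be the characteristic polynomial of Frobenius on the first term. Then $N_1=f(1)$ is nonzero by Weil's theorem. Applying $f(\mathrm{Frob})$ to a lift of $1$ gives an invariant character $\mathsf s$, whose restriction to $\widehat{\mathbf G}_m$ is $N_1$.

We now recall how $\mathsf h$ is defined on $\widehat G$. Through logarithms, it is given by a linear retraction of $\operatorname{Lie}G=D_{\rm dR}(V_pG)/\mathrm{Fil}^0$ onto $\operatorname{Lie}\mathbf G_m$. By weights, $D_{\rm cris}(\mathbf Q_p(1))$ has a unique Frobenius-stable complement in $D_{\rm cris}(V_pG)$. Lift to it the chosen complement of $\mathrm{Fil}^0$ in $D_{\rm dR}(V_pA_0)$. The image of this lift is the kernel of the retraction.

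On the $\mathfrak p$-part, the chosen complement is $D_{\rm dR}(V_p\widehat A_{\mathfrak p})$. The subspace $V_p(\ker\mathsf s)$ is a Galois-stable lift of $V_p\widehat A_{\mathfrak p}$, so its $D_{\rm cris}$ is the Frobenius-stable lift. Hence the retraction kills $\operatorname{Lie}(\ker\mathsf s)$, and equals $d\mathsf s/N_1$ on $\operatorname{Lie}\widehat G_{\mathfrak p}$. ∎

We apply the lemma to $G=\mathrm i^*G_Z$, for $Z$ of degree zero on $X_{K'}$. If $D$ has degree zero and $RD$ is prime to $Z$, put
$$g_Z(D)=\big([RD]_Z,\ \mathrm p[D]\big)\in G .$$
This is additive in $D$. For $D$ defined over $K'$ we have $\langle Z,RD\rangle_{K'}=\mathsf h(g_Z(D))$.

### 4.3. A congruence at nonsplit places

**Proposition 4.3.1.** *Suppose that $v$ is nonsplit. There are $R_w\in\mathscr H-\mathfrak m$ and $n_0$ with the following property. If $Z$ is an integral divisor of degree zero supported on $\mathscr C_{n_0}$, and $D\in\mathscr HR_w[1]$, then $g_Z(D)$ is integral and congruent to the identity modulo $p^2$.*

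*Proof.* Put $B=B(v)$. All our CM points lie in the tube of the supersingular locus. This tube is uniformised as
$$B^\times\backslash\big(\mathscr M\times\mathbf B^{v\infty\times}/U^v\big),$$
where $\mathscr M$ is a Lubin–Tate space with a continuous action of $B_v^\times$; see [Ca] and [YZZ, §8.2]. Write $[1]=(z_0,b_0)$. The map
$$\iota\colon\Sigma=B^\times\backslash B_{\mathbf A^\infty}^\times/U^v\to X(\mathbf C_p),\qquad b\mapsto(b_vz_0,b^v),$$
is continuous and $\mathscr H$-equivariant. Its source is compact, and its image contains $[1]$.

*Discs avoiding $\mathscr C_n$.* On the curve of level $\mathrm{GL}_2(\mathscr O_{F,v})U^v$, the supersingular tubes are open unit discs. By Gross [Gr, §5], the coordinate of a CM point of conductor $\varpi_v^s$, $s\ge1$, is a uniformiser of the corresponding local ring class field. So its absolute value tends to $1$ as $s\to\infty$. By Lemma 4.1.1, the conductors on $\mathscr C_n$ tend to infinity.

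Hence each $x\in\iota(\Sigma)$ is the centre of an open disc $\Omega_x=\{|\tau|<1\}$ in $X$ which misses $\mathscr C_n$ for large $n$. Shrink it so that $\mathrm p[z-x]$ reduces to zero for all $z\in\Omega_x$. Finitely many of the smaller discs $\Omega_x'=\{|\tau|\le|p^2|\}$ cover $\iota(\Sigma)$. Choose $n_0$ so that the corresponding $\Omega_x$ miss $\mathscr C_{n_0}$.

*The Schwarz lemma.* The set $\mathscr C_{n_0}$ is Hecke-stable. So $z\mapsto g_Z(z-x)$ is an analytic map on $\Omega_x$, and it sends $x$ to the identity. Trivialise the integral $\mathbf G_m$-torsor $G\to A_0$ near the zero section, compatibly with the identity.

The coordinates of our map in the formal group of $A_0$ are bounded by $1$ and vanish at $\tau=0$. So they lie in $\tau\mathscr O_{\mathbf C_p}[[\tau]]$. Its $\mathbf G_m$-coordinate is an analytic function without zeros on the open disc, with value $1$ at $0$. So it lies in $1+\tau\mathscr O_{\mathbf C_p}[[\tau]]$. Therefore, whatever $Z$ is,
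$$g_Z(z-x)\equiv1\pmod{p^2}\qquad(z\in\Omega_x').\tag{4.3.1}$$

*The Hecke operator.* By compactness there is an open compact subgroup $U'\subset B_v^\times$ such that $\iota$ maps each $U'$-orbit into one of the chosen $\Omega_x'$. The set $\Sigma/U'$ is finite. The algebra $B_v$ is division, and $\sigma_v$ is a principal series. So $\nu$ does not occur in $\mathbf Z[\Sigma/U']$, by Jacquet–Langlands and strong multiplicity one. Choose $R_w\in\mathscr H-\mathfrak m$ killing this module.

Each $D\in\mathscr HR_w[1]$ is then the image of a formal sum of points of $\Sigma$ whose coefficients add up to zero on every $U'$-orbit. So $D$ is an integral combination of divisors $z-x$ as in (4.3.1). ∎

### 4.4. Decay of the local heights

*Proof of Proposition 3.5.3.* Let $R'\in\mathscr H-\mathfrak m$ have degree zero and be divisible by $R_w$ for each of the finitely many places $w\mid p$ of $H$ lying over a nonsplit place. Put
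$$T=\epsilon RR',\qquad D=R'[1].$$
Then $T$ has degree zero, and $\nu(T)\neq0$ in $M_{\mathfrak p}$.

Fix $w$ and $y$, and put $Z_n=T^{\rm t}D_{p^ny}$. It suffices to show that $\ell_K\langle Z_n,T[1]\rangle_K\to0$.

Given $m$, Lemma 4.1.2 writes $Z_n$, for large $n$, as the trace of a divisor $Z_n'$ on $X_{K_m}$ with the same coefficients. By (3.3.1),
$$\langle Z_n,T[1]\rangle_K=\mathrm N_{K_m/K}\langle Z_n',T[1]\rangle_{K_m}.$$
The divisor $Z_n'$ has degree zero, because the components of $X$ are defined over $K$. Since $\mathscr O_{\mathbf C_p}$ is flat over $\mathbf Z$, it is a combination of integral divisors $Z$ of degree zero on $X_{K_m}$, supported on $\mathscr C_{v(p^ny)}$, with coefficients bounded independently of $m$ and $n$. For each such $Z$,
$$\langle Z,T[1]\rangle_{K_m}=\sum_ic_i\,\mathsf h(g_i),\qquad g_i=g_Z(R_iD).$$
The point $g_i$ lies over $\nu(R_i)\,\mathrm p[D]$. The residue fields of the $K_m$ stabilise, so one $N_1$ works in Lemma 4.2.1 for all large $m$.

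*Nonsplit $v$.* By Proposition 4.3.1, each $g_i$ is congruent to $1$ modulo $p^2$. So $g=\prod g_i^{c_i}$ is defined in $\widehat G$, and satisfies the same congruence. By the choice of $\epsilon$, it lies in $\widehat G_{\mathfrak p}$. Lemma 4.2.1 gives
$$N_1\langle Z,T[1]\rangle_{K_m}=\mathsf s(g)\in1+p^2\mathscr O_{K_m}.$$
The norm of this element lies in $\exp\big(p^2\operatorname{Tr}_{K_m/K}\mathscr O_{K_m}\big)$. By (4.1.2), its image under $\ell_K$ tends to $0$ as $m\to\infty$, uniformly in $Z$.

*Split $v$.* We use (4.1.1). The valuation contributes a multiple of $m_w(Z_n,T[1])$, which vanishes by Lemmas 3.5.1 and 3.5.2. It remains to treat $\rho_w$.

Let $N_0\ge1$ kill the reduction of $\mathrm p[D]$. Then $g_i^{N_0}=u_ig_i'$, with $u_i\in K_m^\times$ and $g_i'$ in $\widehat G$. Again $\prod g_i'^{\,c_i}$ lies in $\widehat G_{\mathfrak p}$. By Lemma 4.2.1, $N_0N_1\langle Z,T[1]\rangle_{K_m}$ lies in the image of $K_m^\times\hat\otimes\mathbf Z_p$. By class field theory, $\rho_w\circ\mathrm N_{K_m/E_w}$ maps this group into $p^m\mathbf Z_p$.

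In both cases, letting $m\to\infty$ gives the required limit. ∎

This proves Proposition 3.5.3. Theorem 3.4.1 follows, and Theorem A follows from it by Lemma 3.4.2.

## Appendix A. The local integral at $p$

Fix $v\mid p$ and drop it from the notation. Let $\lambda$ be a smooth character of $F^\times$, and put $\vartheta=\chi\cdot(\lambda\alpha|\cdot|)\circ q$. If $E$ is split, $\gamma(\vartheta,\psi_E)$ denotes the product of the two local factors.

**Proposition A.1.** *Let $P(\lambda)$ be the integral of (Y3) for the data $\delta$, $\phi_\lambda$, $W_n$ of §3, with $n$ large in terms of the conductor of $\lambda$. Then*
$$P(\lambda)=C'\,\gamma(\vartheta,\psi_E)^{-1},$$
*where $C'\ne0$ is independent of $\lambda$ and $n$. If $|\lambda|=|\cdot|^s$ with $s>-1/2$, the integral converges absolutely. For unramified $\lambda$, this convergence also holds with $\delta^\circ$ in place of $\delta$.*

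*Proof.* We ignore nonzero constants coming from measures. Move the centre to the torus, and write $g=a(y)w_0n(b)$. Then $dg=|y|^{-1}d^\times y\,db$ and $\delta(g)=y$. Substituting $y=q(t)/u$, we obtain
$$P(\lambda)=\int_{E^\times}\int_{1+p^r\mathscr O_F}\int_F\chi(t)\,\lambda\Big(\frac{q(t)}u\Big)\,W_n\Big(a\Big(\frac{q(t)}u\Big)w_0n(b)\Big)\,\Psi(b,u,t)\ db\,d^\times u\,d^\times t,$$
where
$$\Psi(b,u,t)=\int_{\mathbf B}\phi_\lambda(x,u)\,\psi(buq(x))\,\psi_E(x_1t)\,dx .$$
The integral over $x_2$ shows that $\Psi$ has compact support in $b$. The integral over $x_1$ then shows that it has compact support in $t\in E$. So for large $n$, the Whittaker factor equals $(\alpha|\cdot|)(q(t))$ on the support of $\Psi$. Its absolute value is $|q(t)|^{1/2}$, which gives the convergence. The same holds for $\delta^\circ$, since $|\delta^\circ/\delta|$ is bounded above and below on that support.

Let $\Delta$ be the density of the image under $q$ of the Haar measure on $\mathrm j(1+p^r\mathscr O_E)$. It is locally constant and nonnegative, and $\Delta(-1)>0$. By Fourier inversion, $\int\Psi\,db=\lambda(u)\widehat\Phi(t)$, where
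$$\Phi(x_1)=\mathbf 1_{1+p^r\mathscr O_E}(x_1)\,\Delta(-q(x_1))\,\lambda(q(x_1)).$$
The variable $u$ now drops out, and Tate's local functional equation gives
$$P(\lambda)=\int_{E^\times}\widehat\Phi\,\vartheta\,d^\times t=\gamma(\vartheta,\psi_E)^{-1}\,\vartheta(-1)\int_{E^\times}\Phi\,\vartheta^{-1}|\cdot|_E\,d^\times t .$$
We have $\vartheta(-1)=\chi(-1)$. The last integral is $\int_{1+p^r\mathscr O_E}\Delta(-q(t))\,d^\times t$, which is positive and independent of $\lambda$. ∎
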